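\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sG}{\mathsf G}\newcommand{\sL}{\mathsf L}\newcommand{\sM}{\mathsf M}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Sharp spectral stability criterion for nonlinear Dirac equation in 1D with higher order nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the solitary waves $\phi_\omega(x)e^{-i\omega t}$, $0<\omega<m$, of the Soler model
\[
i\partial_t\psi=-i\alpha\partial_x\psi+m\beta\psi-(\psi^*\beta\psi)^k\beta\psi,
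\qquad \psi(x,t)\in\mathbb C^2,\quad x\in\R .
\]
For every integer $k\ge2$ and every frequency, we prove that the linearization has no eigenvalues off the real and imaginary axes, and that the Vakhitov--Kolokolov condition $Q'(\omega)\le0$ is necessary and sufficient for spectral stability. Thus all solitary waves of the quintic model are spectrally stable, while for each $k\ge3$ stability changes at exactly one frequency. The main step is to exclude bifurcations at and beyond the embedded thresholds, where waves of both signs of energy propagate.
\end{abstract}

\section{Introduction}

For ground states of the nonlinear Schr\"odinger equation, spectral stability is decided by the slope of the charge $Q(\omega)$ \cite{VK,GSS}. The proof starts from the nonnegativity of the operator $L_-$, which confines the eigenvalues of the linearization to the two axes. In the Soler model \cite{Sol} this operator is unbounded in both directions. Eigenvalues off the axes are then possible, and they do occur in related systems \cite{BPZ}. This leaves the following question.

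\begin{verse}\it
Does the sign of $Q'(\omega)$ decide the spectral stability of Soler solitary waves of arbitrary amplitude?
\end{verse}

In one dimension, the answer is known for $\omega$ close to $m$. Comech \cite{Com} proved instability for $k\ge3$; see also \cite{CGG}. Boussa\"id and Comech \cite{BC19} proved spectral stability for $1<k\le2$, and the case $k=1$ is treated in \cite{BCLM}.

Less is known away from this limit. Collisions of eigenvalues at the origin are characterized in \cite{BCS}, which also contains numerical spectra for $k=2,3$. Bifurcations from the essential spectrum are studied in \cite{BC16}. The closest work to ours is that of Aldunate, Ricaud, Stockmeyer and Van Den Bosch \cite{ARSV}. They exclude real unstable eigenvalues in a region of the $(k,\omega)$-plane, and identify the exclusion of eigenvalues off the axes as the missing step towards spectral stability.

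We answer the question affirmatively for all integers $k\ge2$ and all $\omega$. The proof continues the Evans function (cf.\ \cite{PW}) from the nonrelativistic limit. Between the embedded thresholds $\pm i(m+\omega)$, a form of the classical Krein signature argument applies. At and beyond them, an unstable eigenvalue could be born from a solution which radiates equal amounts of positive and negative energy. We observe that then \emph{every} real solution of the same parity would be balanced in this way, so it suffices to find one that is not. We do this with indefinite quadratic forms which are monotone in $x$, in the spirit of Sonin's method for scalar equations.

The result is stated in Section~\ref{s2}. Section~\ref{s3} sets up the linearization and states the key Proposition~\ref{key}, which is proved in Sections~\ref{s4} and~\ref{s5}. The continuation argument is in Section~\ref{s6}.

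\section{Main result}\label{s2}

By scaling and a change of basis we take $m=1$, $\alpha=-\sigma_2$, $\beta=\sigma_1$. Let $\phi=\phi_\omega$ be the real profile of the solitary wave, $S=\phi^*\beta\phi$, and $Q(\omega)=\int_\R|\phi|^2dx$. The linearization at this wave is
\[
A_\omega=\begin{bmatrix}0&\sL_-\\-\sL_+&0\end{bmatrix},\qquad
\begin{aligned}
\sL_-&=-i\alpha\partial_x+(1-S^k)\beta-\omega,\\
\sL_+&=\sL_--2kS^{k-1}(\beta\phi)(\beta\phi)^T .
\end{aligned}
\]
Its essential spectrum in $L^2(\R,\mathbb C^4)$ is $\{\lambda\in i\R:|\lambda|\ge1-\omega\}$, and the rest of the spectrum consists of eigenvalues \cite{BC16}. The wave is \emph{spectrally stable} if $\sigma(A_\omega)\subset i\R$.

\begin{theorem}\label{main}
Let $k\ge2$ be an integer and let $0<\omega<1$. Then $\sigma(A_\omega)\subset\R\cup i\R$. If $Q'(\omega)\le0$, the solitary wave is spectrally stable. If $Q'(\omega)>0$, then $A_\omega$ has exactly one positive eigenvalue, with one-dimensional eigenspace.

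For $k=2$ all solitary waves are spectrally stable. For $k\ge3$ the charge has a unique critical point $\omega_k$, and the wave is spectrally stable if and only if $\omega\le\omega_k$.
\end{theorem}

\begin{remark}
For pure powers, this settles two questions left open in the remarks of \cite[Section 2]{Com}. The instability found there disappears at the zero of $Q'$, and no eigenvalues bifurcate from the imaginary axis into the open quadrants.
\end{remark}

\begin{remark}
The proof also applies to $|\psi^*\beta\psi|^k$ with real $k\ge4$. We make no claim about other powers or about nonlinear stability. Decimal constants below are rounded bounds for explicit elementary expressions.
\end{remark}

\section{Nonlinear Dirac equation}\label{s3}

\subsection*{Solitary waves}

Let $\epsilon=\sqrt{1-\omega^2}$. For $x\ge0$ put
\[
y=\frac{\epsilon^2}{1+\omega\cosh 2k\epsilon x},\qquad g=1-y,\qquad \rho=\sqrt{g^2-\omega^2}.
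\]
Then $S^k=(k+1)y$ and $\phi=(\phi_1,\phi_2)=\sqrt{S/(2\omega)}\,(\sqrt{g-\rho},\sqrt{g+\rho})$, with $\phi(-x)=\beta\phi(x)$. One has
\begin{equation}\label{flow}
y'=-2k\rho y,\qquad S'=-2\rho S,\qquad \rho'=2kgy .
\end{equation}

\begin{lemma}\label{charge}
If $k=2$, then $Q'<0$. If $k\ge3$, there is $\omega_k\in(0,1)$ such that $Q'(\omega)$ has the sign of $\omega-\omega_k$.
\end{lemma}

\begin{proof}
Let $p=1/k$ and $F(\omega)=\int_0^\infty(1-\omega\cosh\theta)_+^p\,d\theta$. The substitution $g=\omega\cosh\theta$ gives $Q=\omega^{-1}\int_\R gS\,dx=-(k+1)^pF'$. Moreover,
\[
\omega(1-\omega^2)F''+\big(1-2(1-p)\omega^2\big)F'+p(1-p)\omega F=0 .
\]
Indeed, for $p>2$ the left side is the integral of $-p\,\partial_\theta[\sinh\theta\,(1-\omega\cosh\theta)_+^{p-1}]$, and it is analytic in $p$. Differentiating, we find at any critical point of $Q$ that
\[
(1-\omega^2)Q''=\big(\omega^{-2}+(1-p)(2-p)\big)Q>0 .
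\]
So $Q$ has at most one critical point, a strict minimum. Clearly $Q\to\infty$ as $\omega\to0$. Near $\omega=1$, $F$ is $(1-\omega)^{p+1/2}$ times a positive analytic function. For $k\ge3$ this gives $Q\to\infty$. For $k=2$ the differential equation gives $Q'(1)=-\frac78Q(1)<0$.
\end{proof}

\subsection*{Linearization at a solitary wave}

Write $\lambda=-iz$, $\Lambda=z^2$ and $\mu=\Lambda-4\omega^2$. Time will not appear again, and we set
\begin{gather*}
t=1/g\in(1,1/\omega],\qquad E=t-1,\qquad R=\rho t=\sqrt{1-\omega^2t^2},\\
M=kt^2E,\qquad B=t^2+M,\qquad \Gamma=k(k+1)E,\\
\Pi=\Lambda t^2+4\omega^2M,\qquad V_0=R^2+2\omega^2M .
\end{gather*}
A dot denotes the derivative in $\xi=\int_0^xg\,dx$. Thus
\[
\dot t=-2kREt,\qquad \dot S=-2RS,\qquad \dot R=2\omega^2M .
\]

For $z\ne0$ the eigenvalue problem is equivalent to
\begin{equation}\label{ev}
\sL_-I=X,\qquad \sL_+X=\Lambda I .
\end{equation}
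With $\frac12(X\pm zI)=\big((\sigma_\pm+\delta_\pm)\phi_1,(\sigma_\pm-\delta_\pm)\phi_2\big)$, this reads
\begin{align*}
\omega\dot\sigma_\pm&=\mp zR\sigma_\pm+(2\omega\pm z)\delta_\pm,\\
\omega\dot\delta_\pm&=\mp z\sigma_\pm+(2\omega\pm z)R\delta_\pm-\omega\Gamma(\sigma_++\sigma_-).
\end{align*}
For $w_\pm=\sqrt S\sigma_\pm$ we get $\omega(\dot w_\pm-Rw_\pm)=(2\omega\pm z)\sqrt S(\delta_\pm-R\sigma_\pm)$ and
\begin{equation}\label{w}
\ddot w_\pm=(V_0-\Pi\mp2\omega zB)w_\pm-\frac{2\omega\pm z}{\omega}\,\Gamma\,(w_++w_-).
\end{equation}
If $\mu\ne0$, this system is equivalent to \eqref{ev}. The symmetry $X(x)\mapsto\beta X(-x)$ reduces it to $x\ge0$, with the \emph{even} condition $\dot w(0)=0$ or the \emph{odd} condition $w(0)=0$. In terms of $u=w_++w_-$ and $j=\omega(w_--w_+)$,
\begin{equation}\label{uj}
\ddot u=(V_0-\Pi-4\Gamma)u+2zBj,\qquad
\ddot\jmath=(V_0-\Pi)j+2z(\Gamma+\omega^2B)u .
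\end{equation}

At infinity, \eqref{w} tends exponentially fast to $\ddot w_\pm=-\nu_\pm^2w_\pm$, where $\nu_\pm^2=(z\pm\omega)^2-1$. For $z\ge1+\omega$ we take $\nu_+>\nu_-\ge0$. Every real solution then has limits
\[
\mathcal E_\pm=\lim_{x\to\infty}(\dot w_\pm^2+\nu_\pm^2w_\pm^2).
\]

\begin{proposition}\label{key}
Let $z\ge1+\omega$. For each parity there is a real solution of \eqref{w} with $(z+2\omega)\mathcal E_->(z-2\omega)\mathcal E_+$.
\end{proposition}

\begin{corollary}\label{noout}
For $z\ge1+\omega$, no nonzero even or odd solution satisfies $w_\pm=c_\pm e^{i\nu_\pm x}+o(1)$ as $x\to\infty$.
\end{corollary}

\begin{proof}
The Wronskian $\sum_\pm(w_\pm\dot{\tilde w}_\pm-\dot w_\pm\tilde w_\pm)/(2\omega\pm z)$ is constant, and it vanishes for solutions of the same parity. Taking $\tilde w=\bar w$ gives
\[
\nu_+|c_+|^2/(z+2\omega)=\nu_-|c_-|^2/(z-2\omega).
\]
If $\nu_->0$, then $\Re w$ and $\Im w$ span the real solutions of this parity, and all of these satisfy $(z+2\omega)\mathcal E_-=(\nu_-/\nu_+)(z-2\omega)\mathcal E_+$. If $\nu_-=0$, then $c_+=0\ne c_-$, and the Wronskian with $w$ shows that they all have $\mathcal E_-=0$. Both conclusions contradict Proposition~\ref{key}.
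\end{proof}

\section{Beyond the embedded threshold: moderate $z$}\label{s4}

Put $\Lambda_2=6.4$ and $\Lambda_k=\frac49k^2(k+1)$ for $k\ge3$. In this section we prove Proposition~\ref{key} when
\begin{equation}\label{range}
\Lambda\le\Lambda_k,\qquad\text{or}\qquad k=2,\ \ \Lambda\le9,\ \ \omega\ge\tfrac23 .
\end{equation}

\subsection*{A monotone quadratic form}

Let $s=\sqrt\mu/z$, $d=\Lambda s$, $b_1=(\Lambda-d)/2$ and $b_2=(\Lambda+d)/2$. Then $b_1b_2=\Lambda\omega^2$ and $b_1=2\omega^2/(1+s)$. By \eqref{uj}, the functions $n_1=j+b_2u/z$ and $n_2=j+b_1u/z$ satisfy
\[
\ddot n_1=2u_2n_2-2u_0n_1,\qquad \ddot n_2=2u_1n_1-2u_0n_2,
\]
where $u_i=\Gamma+b_iB$ for $i=1,2$, and $2u_0=2\Gamma+\Pi-V_0>0$. Define
\begin{align}
G(n)&=n_1n_2=j^2+zuj+\omega^2u^2,\notag\\
U(n)&=u_1n_1^2-2u_0n_1n_2+u_2n_2^2\notag\\
&=V_0G+\mu\big[M(j^2+\omega^2u^2)-zt^2uj+\Gamma u^2\big].\label{U}
\end{align}
The form $H=G(\dot n)-U(n)$ satisfies
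\[
\dot H=|\dot t|\,U_t(n),\qquad H(\infty)=\omega\big[(z+2\omega)\mathcal E_--(z-2\omega)\mathcal E_+\big].
\]

The form $U_t=\partial_tU$ is positive definite. Since $0\le\partial_tV_0\le2\omega^2M_t$, it suffices to check this with $\partial_tV_0$ replaced by either endpoint. For the endpoint $0$, use $M_t\ge kt^2$ and $\Lambda<k^2(k+1)$. For the other, the diagonal part is $(\Lambda-2\omega^2)M_t(j^2+\omega^2u^2)+\mu\Gamma_tu^2$, and the coefficient of $uj$ lies between $-2z\mu t$ and $2z\omega^2M_t$. Both extremes give definite forms, the second because $\Lambda-2\omega^2\ge z\omega$.

We need a solution with $H(\infty)>0$. The difficulty is that $H(0)$ may be negative on all even solutions.

The convex function $B/E=t^2(k+1/E)$ has its minimum at $E_*$, where $2kE_*^2+E_*=1$. Put $E_c=\min(E_*,1/(ks))$. For $k=2$ we have $E_c=E_*=0.390\ldots$, and for $k\ge3$ we have $1/k\le E_c\le E_*\le1/3$. Let $t_\circ$ be the smallest $t\in[1+E_c,1/\omega]$ at which $U\ge0$; if there is none, let $t_\circ=1/\omega$. A subscript $\circ$ denotes values at this point. We write
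\[
Y=kE_\circ,\qquad \zeta=\Gamma_\circ/B_\circ .
\]
If $\xi_\circ>0$, then $Y\ge0.78$.

We always have $t_\circ\le3/2$. Indeed,
\begin{equation}\label{det}
4(u_1u_2-u_0^2)=\mu(4M\Gamma+4\omega^2M^2-\Lambda t^4)+V_0(4\Gamma+2\Pi-V_0).
\end{equation}
If $\omega<2/3$ and $t=3/2$, both terms are nonnegative for $k\ge3$. For $k=2$ their sum is at least $-5.4\Lambda+11+4.5\Lambda>0$.

Finally, set
\[
\kappa=\frac{(\sqrt{u_2}-\sqrt{u_1})^2}{B}\bigg|_{t_\circ},\qquad
q=V_0+\mu M-\kappa B,\qquad \gamma=\sqrt{(1-\kappa/\epsilon^2)_+}\,.
\]
Then
\begin{equation}\label{Ut}
\tilde U:=U-qG=\frac B{B_\circ}\tilde U_\circ+(\Gamma-\zeta B)(n_1-n_2)^2,\qquad
\tilde U_\circ=(\sqrt{u_{1\circ}}\,n_1-\sqrt{u_{2\circ}}\,n_2)^2 .
\end{equation}
Since $q_\circ=2(\sqrt{u_1u_2}-u_0)_\circ$, the inequality $q_\circ>0$ implies $E_\circ\le E_c$. The next two lemmas prove Proposition~\ref{key} in the range \eqref{range}.

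\begin{lemma}\label{cone}
For each parity there is a nonzero real solution such that, at $\xi_\circ$, the vectors $n$ and $v=\dot n-\gamma Rn$ have nonnegative components and $G(v)\ge\tilde U_\circ(n)$.
\end{lemma}

\begin{lemma}\label{tail}
Such a solution has $H(\infty)>0$.
\end{lemma}

\subsection*{Proof of Lemma~\ref{cone}}

If $\xi_\circ=0$, the initial data can be chosen directly. So let $\xi_\circ>0$; then $E_c\le E_\circ\le1/2$ and $q_\circ\ge0$.

\smallskip\noindent\emph{Step 1: an invariant cone.}
We shall construct positive functions $r,\hat u$ on $[t_\circ,1/\omega]$ with $r_\circ=\sqrt{u_{2\circ}/u_{1\circ}}$ and $\hat u_\circ=\sqrt{u_{1\circ}u_{2\circ}}$, such that:
\begin{itemize}
\item[(a)] $2\hat u\ge2u_0+\gamma\dot R+\gamma^2R^2$;
\item[(b)] $f_1:=ru_1-\hat u\ge0$ and $f_2:=u_2-r\hat u\ge0$;
\item[(c)] $\dot r^2\hat u\le4rf_1f_2$;
\item[(d)] $r$ and $\hat u/(rS^{2\gamma})$ are nondecreasing in $t$.
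\end{itemize}
Given these, let $l=n_1-rn_2$ and $F=S^{-\gamma}(v_1v_2-\hat ul^2/r)$. As long as $n,v\ge0$, conditions (a) and (d) give
\[
S^\gamma\dot F\ge2f_1n_1v_1/r+2f_2n_2v_2-2\hat u|\dot r|\,ln_2/r .
\]
If $F\ge0$, the right side is nonnegative. For $l\le0$ this follows from (b). For $l>0$, the first two terms add up to at least $4\sqrt{f_1f_2\hat ur}\,ln_2/r$, and (c) applies. Hence the conditions $n\ge0$, $v>0$, $F>0$ persist from $\xi=0$ to $\xi_\circ$. The odd data $n=0$, $v=(1,1)$ satisfy them, and the even data $n=(r,1)$, $v=0$ are a limit of data which do. This gives the lemma.

\smallskip\noindent\emph{Step 2: the choice of $\hat u$.}
Note that $\kappa=d(r_\circ-1)/(r_\circ+1)$ and $r_\circ b_1<z\omega$. There are two cases.

Case (i): $\mu M_\circ\ge\kappa B_\circ$. Then $q_\circ>0$ and $E_\circ=E_c$. Put
\[
\hat u=\Gamma+\Pi/2+c,\qquad c=(\mu M_\circ-\kappa B_\circ)/2,\qquad e=\Lambda/2-r_\circ b_1 .
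\]

Case (ii): $\mu M_\circ<\kappa B_\circ$. Put
\[
\hat u=u_0+c=\Gamma+\omega^2M+\tfrac12(\Lambda+\omega^2)t^2-\tfrac12+c,\qquad
c=\tfrac12q_\circ,\qquad e=\tfrac12(\Lambda+\omega^2)-r_\circ b_1 .
\]
In this case the first term in \eqref{det} is negative at $t_\circ$, that is,
\begin{equation}\label{big}
\Lambda>4k^2(k+1)y_\circ^2+4\omega^2Y^2 .
\end{equation}
So $\Lambda\ge3.78+2.4\omega^2$ and $\omega^2\le0.52$ if $k=2$, and $\Lambda\ge9+4\omega^2$ if $k\ge3$. It follows that $s\ge3/4$. Also $\kappa>\mu Y/(1+Y)\ge0.43\mu\ge\epsilon^2$, whence $\gamma=0$ and $r_\circ\ge3/2$.

In both cases (a) holds, $c\ge0$, and $0<e\le d/2$.

\smallskip\noindent\emph{Step 3: estimates with $r$ frozen.}
Let $f_i^\circ$ denote $f_i$ with $r=r_\circ$. If $f=c_0\Gamma+c_1M-c_2t^2+c_3$ vanishes at $t_\circ$, then
\begin{equation}\label{dd}
f/(t-t_\circ)=c_1kE(t+t_\circ)+c_2(1/E_\circ-E)-c_3/E_\circ .
\end{equation}
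We claim that
\begin{equation}\label{f1}
f_1^\circ\ge e(t-t_\circ)(4-t-t_\circ),\qquad t_\circ\le t\le1/\omega .
\end{equation}
For $f_1^\circ$ we have $c_2=e$ in both cases.

In case (ii), $c_1=r_\circ b_1-\omega^2\ge0$ and $c_3\le1/2$, so it suffices that
\[
2e(1-E_\circ)^2+4c_1kE_\circ^2\ge1 .
\]
For $k\ge3$ this holds because $2e\ge(z-\omega)^2\ge4$. For $k=2$, by \eqref{big}, the left side is at least $(\Lambda-\omega^2)(1-E_\circ)^2\ge48y_\circ^2(1-E_\circ)^2\ge4/3$.

In case (i), write $r_\circ=1+\varsigma s$. Then $c_1=(\varsigma-1)sb_1$ and $c_3\le0$, so \eqref{f1} follows from \eqref{dd} if $\varsigma\ge1$. For $\varsigma<1$, let $\bar M=(M-M_\circ)/(t-t_\circ)$. Since $e=\mu/2-c_1$, \eqref{f1} says that
\[
(r_\circ-1)k(k+1)\ge|c_1|(\bar M+4)+2\mu .
\]
Now $(r_\circ-1)\zeta=d/(r_\circ+1)-(r_\circ-1)b_1\ge\frac d2(1-\varsigma+\varsigma s/2)$. So it suffices that
\[
(B_\circ/E_\circ)(1-\varsigma+\varsigma s/2)\ge(1-\varsigma)(1-s)(\bar M+4)+4s .
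\]
This is affine in $\varsigma$, and it holds at $\varsigma=1$ because $B/E\ge8$. At $\varsigma=0$ we use
\[
B_\circ/E_\circ-4\ge k+1/E_\circ\ge k(1+s),\qquad \bar M\le k\omega^{-2}(1+2\omega E_\circ).
\]
As $\omega^2(1+s)/(1-s)=(z+\sqrt\mu)^2/4$, it remains to see that $z+\sqrt\mu\ge2+2\omega E_\circ$. We have $\mu\ge(1-\omega)(1+3\omega)$. For $\omega\le2/3$, use $\sqrt\mu\ge1$ and $E_\circ\le1/2$. For $\omega\ge2/3$, use $\sqrt\mu\ge3(1-\omega)$ and $\omega E_\circ\le1-\omega$. This proves \eqref{f1}.

Next we show that $f_2^\circ\ge0$ for $t\le3/2$. With $\varpi=u_1/\Gamma$,
\begin{equation}\label{f2}
f_2^\circ-r_\circ f_1^\circ=u_2-r_\circ^2u_1=\frac{dE}{\varpi_\circ}\Big(\frac BE-\frac{B_\circ}{E_\circ}\Big).
\end{equation}
This settles the case $E_\circ\ge E_*$. Otherwise $k>3$, $E_\circ<1/3$ and $Y\ge1/s$. We apply \eqref{dd} to $f_2^\circ$, for which $c_1\ge b_2-2r_\circ\omega^2\ge0$.
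\begin{itemize}
\item In case (i), $c_2=(\varsigma-1)d/2$ and $c_3=-r_\circ c$. Only $\varsigma<1$ needs attention. Then $\kappa\le\varsigma\mu/2$, so $2c\ge(1-\varsigma)\mu Y\ge(1-\varsigma)d$, which suffices.
\item In case (ii), $c_2\ge(r_\circ/2-1)\Lambda$ and $c_3\le r_\circ/2$. Here $\kappa/d>s/(1+s)$, so $r_\circ>1+2s\ge5/2$. Thus $(1-2/r_\circ)\Lambda(1-EE_\circ)\ge1$, which suffices.
\end{itemize}
So (b) and (c) hold for $t\le3/2$ with $r=r_\circ$.

\smallskip\noindent\emph{Step 4: the choice of $r$ for $t>3/2$.}
Now $\omega<2/3$ and $\Lambda\le\Lambda_k$. Put
\[
\delta=(t-\tfrac32)_+,\qquad \Delta=\frac{4\delta^2}{3(\delta+3/4)},\qquad
r=r_\circ+\frac{eE\Delta}{u_1}=r_\circ+\frac{e\Delta}{k(k+1)\varpi}.
\]
By convexity, $B_\circ/E_\circ\le\frac94(k+2)$, which is the value of $B/E$ at $t=3/2$. Also $b_1\le\frac54\omega^2$. Hence for $t\ge3/2$ we have $\varpi_\circ\le\varpi\le2$ and $0\le t\varpi_t\le2(\varpi-1)\le\varpi$. Since $\Delta/t$ increases and $\Delta_t=\frac43\delta t/(\delta+\frac34)^2$, we get
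\begin{equation}\label{rt}
0\le r_tu_1\le eE\Delta_t\le\Lambda t\delta/E,\qquad
|\dot r|\le\varrho:=\frac{2eEt\Delta_t}{(k+1)\varpi}.
\end{equation}
By \eqref{f1}, $f_1^\circ\ge e\delta(1-\delta)$, and so
\[
f_1\ge e\delta\,\mathfrak a,\qquad \mathfrak a=\frac{2t+1}6+\frac1{4t-3}.
\]
As $\hat u=ru_1-f_1$, both (b) and (c) will follow from
\begin{equation}\label{rot}
\varrho^2u_1/4\le f_1\big(f_2+\varrho^2/(4r)\big).
\end{equation}
Since $E^3t\le(\delta+\frac34)^4$, the left side is at most $\frac{16k}{9(k+1)}e^2\delta^2t^3/\varpi_\circ$. Put
\[
\mathfrak p=4t^2-3.7t+1=4\delta^2+8.3\delta+4.45 .
\]
Then $\mathfrak a\mathfrak p-\frac{32}{27}t^3\ge t(0.148t^2-0.567t+0.71)>0$. So it suffices to prove
\begin{equation}\label{cc}
\mathfrak c:=\frac{\varpi_\circ}{e\delta}\Big(f_2+\frac{\varrho^2}{4r}\Big)\ge\frac{3k}{2(k+1)}\,\mathfrak p .
\end{equation}
We have $f_2=(u_2-r_\circ^2u_1)-r_\circ eE\Delta+rf_1^\circ$ and $E\Delta\le\frac43\delta^2$. With \eqref{f2} and $d\ge2e$, this gives
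\begin{equation}\label{cl}
\frac{\varpi_\circ f_2}{e\delta}\ge k(2\delta^2+7\delta+3)+2\delta-3
-r_\circ\varpi_\circ\big(\tfrac73\delta-1\big)-\varpi_\circ(r-r_\circ)(\delta-1)_+ .
\end{equation}
Here $(r_\circ\varpi_\circ)^2=1+\Lambda/\zeta+\Lambda\omega^2/\zeta^2$ and $1/\zeta\le\frac{9(k+2)}{4k(k+1)}$.

For $k\ge3$ we get $r_\circ\varpi_\circ\le1.6k$, and the last term of \eqref{cl} is at most $8k\delta^2/27$ in size. Hence $\mathfrak c\ge k(1.7\delta^2+3.26\delta+2)\ge\frac38k\mathfrak p$, which implies \eqref{cc}.

For $k=2$ we get $1.5\le r_\circ\varpi_\circ\le3.26+2.22/t^2$, using $\omega\le1/t$. Hence $r_\circ\varpi_\circ(\frac73\delta-1)\le7.7\delta-1.45$. The last term of \eqref{cl} is absorbed by the term $\varrho^2/(4r)$ in $\mathfrak c$, because for $\delta\ge1$
\[
r\varpi\,\delta(\delta-1)\le(6.52+0.712\delta)\delta(\delta-1)\le\tfrac89t^3\le\tfrac23E^2t^2\Delta_t^2/\Delta .
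\]
So $\mathfrak c\ge\mathfrak p$, which is \eqref{cc}.

\smallskip\noindent\emph{Step 5: condition (d).}
We have $\partial_t\ln S=1/(kEt)$ and $\hat u/r\le u_1$. In case (ii), $\gamma=0$ and $\hat u_t\ge\Lambda t$, so \eqref{rt} suffices. In case (i) it suffices that
\[
\tfrac12kEt\,\hat u_t-\hat u-\tfrac12k\Lambda t^2\delta\ge0 .
\]
The contributions of $\Gamma$, $M$ and $\Lambda$ to the left side are each nondecreasing, so we only check $t=t_\circ$. There
\[
\hat u\le1.15u_1+u_2/4.6\le1.37\Gamma+(0.218\Lambda+1.87\omega^2)B,
\]
while $Y\ge0.78$ gives
\[
\tfrac12Yt\,\hat u_t=\tfrac12(k+Y)\Gamma+\big(\tfrac12\Lambda+(k+3Y)\omega^2\big)M
\ge1.39\Gamma+(0.219\Lambda+1.9\omega^2)B .
\]
The lemma is proved. \qed

\subsection*{Proof of Lemma~\ref{tail}}

If $q_\circ\le0$, then $H(\xi_\circ)\ge0$, and we are done since $U_t>0$. So assume $q_\circ>0$, and hence $E_\circ\le E_c$. We work on $\xi\ge\xi_\circ$ and remove the term $qG$ by a scalar change of unknown.

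First, $\zeta=(k+1)g_\circ^2Y/(1+Y)\ge\epsilon^2/2$. This follows from $g_\circ\ge2/3$, together with $Y\ge0.78$ if $\xi_\circ>0$, and with $y_\circ\ge\epsilon^2/2$ if $\xi_\circ=0$. Next,
\[
\kappa=\frac{\Lambda\mu}{(\sqrt{\zeta+b_1}+\sqrt{\zeta+b_2})^2}\le\frac{\Lambda\mu}{4\zeta+\Lambda+2z\omega}.
\]
If $\kappa>\mu/2$, this gives $4\zeta<\mu<2\kappa$, and so $\gamma=0$. Thus $\gamma>0$ implies $\kappa\le\mu/2$. In that case, as $M\ge t^2-1$,
\[
q_1:=q-\gamma\dot R-\gamma^2R^2
=(1-\gamma)\omega^2\big(2M-(1+\gamma)(t^2-1)\big)+\mu M-\kappa(B-1)\ge0 .
\]

For $\gamma>0$ let
\[
W=S^{-\gamma}\int_\xi^\infty S^\gamma d\xi,\qquad q_0=\frac1{4W^2},\qquad
\vartheta_0=-\frac{\dot W}{2W}=\sqrt{q_0}-\gamma R .
\]
Since $R$ increases to $\epsilon$, we have $\gamma R\le\sqrt{q_0}\le\gamma\epsilon$. The function $\sqrt W$ solves $\ddot\psi=(q-q_0-q_1)\psi$. Let $\psi$ solve $\ddot\psi=(q-q_0)\psi$ with $\psi/\sqrt W\to1$, and put $\vartheta=-\dot\psi/\psi$. The Wronskian identity for these two functions gives $0\le\vartheta-\vartheta_0\le\int_\xi^\infty q_1$.

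For $\gamma=0$ let $q_0=\vartheta_0=0$, let $\psi$ solve $\ddot\psi=q_+\psi$ with $\psi\to1$, and again put $\vartheta=-\dot\psi/\psi$. In this case $q/M$ is increasing in $t$, so $q>0$ exactly on an initial interval in $\xi$.

In both cases
\begin{equation}\label{th}
0\le\vartheta\le\int_\xi^\infty(q-\gamma^2R^2)_+\,d\xi .
\end{equation}
Define
\[
H^\sharp=\psi^2\big[G(\dot n+\vartheta n)-U(n)+(\ddot\psi/\psi)G(n)\big].
\]
Then $H^\sharp(\infty)$ is a positive multiple of $H(\infty)$. Also $H^\sharp(\xi_\circ)\ge0$, because $\dot n+\vartheta n\ge v+\sqrt{q_0}\,n$ there. If $\gamma=0$ and $q\le0$, then $H^\sharp=H$, which increases. Elsewhere
\begin{equation}\label{Hs}
\dot H^\sharp=\psi^2\big[|\dot t|\,\tilde U_t+4\vartheta\tilde U+4(\vartheta-\vartheta_0)q_0G\big](n).
\end{equation}
We prove below that
\begin{equation}\label{K}
4\vartheta\,(t_\circ-t)\le|\dot t| .
\end{equation}
Granting this, insert \eqref{Ut} into \eqref{Hs}. The function $f=\Gamma-\zeta B$ is strictly concave, $f(t_\circ)=0$, and $f_t(t_\circ)\ge0$ because $E_\circ\le E_*$. So $|\dot t|f_t+4\vartheta f>0$ for $t<t_\circ$. Moreover, $\tilde U_\circ/B_\circ+cG\ge0$ for $0\le c\le4\zeta$, and $q_0\le\epsilon^2\le4\zeta$. Hence the form in \eqref{Hs} is positive definite, and $H(\infty)>0$.

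It remains to prove \eqref{K}. We have
\[
q-\gamma^2R^2\le(2\omega^2+\mu)M-\kappa B+\min(\kappa,\epsilon^2),
\]
and the right side divided by $M$ increases with $t$. So $q-\gamma^2R^2\le CM$, where
\[
Ct_\circ^2=2\omega^2t_\circ^2+\epsilon^2/Y+\eta\mu t_\circ^2,\qquad
\eta=\big(1-\kappa B_\circ/(\mu M_\circ)\big)_+ .
\]
Here $\epsilon^2\le1-\omega^2t_\circ^2+2E_\circ$, and either $\omega t_\circ=1$ or $Y\ge0.78$. So the first two terms add up to at most $3$. If $\eta>0$, the degeneracy of $\tilde U_\circ$, written in the variables of \eqref{U}, gives
\[
\Lambda t_\circ^2(1+\eta Y)^2\le4(1-\eta)(k+2)Y^2 .
\]
Using $(1+\eta Y)^2\ge4\eta(1-\eta)(1+Y)$ and $sY\le1$, we get $\eta\mu t_\circ^2\le\frac12(k+2)\min(Y,1)$. Altogether,
\[
Ct_\circ^2\le2k+Y=k(1+t_\circ).
\]
Finally,
\[
\int_\xi^\infty M\,d\xi=\frac{t^2-1}{2(\epsilon+R)}\le\frac{E(t+1)}{4R},\qquad
t_\circ-t\le\frac{R^2t_\circ^2}{t+t_\circ}.
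\]
With \eqref{th}, these give $4\vartheta(t_\circ-t)\le kRE(t+1)\le|\dot t|$. \qed

\section{Beyond the embedded threshold: large $z$}\label{s5}

We now prove Proposition~\ref{key} when \eqref{range} fails. In particular, $\Lambda>\Lambda_k$.

\subsection*{A second monotone form}

We use a Darboux-type transformation, analogous to the one in \cite{CGNT} for the Schr\"odinger equation. Put
\[
\tau=1+(k-1)y,\qquad T=1+(k^2-1)y,\qquad V=-4k^2y(1-2y),
\]
and let $\sigma=u/\sqrt S$, $J=j/\sqrt S$, $\Theta=ztJ+R\sigma'-2ky\sigma$. From \eqref{uj} and \eqref{flow} one obtains, in turn,
\[
\sigma''+(\Lambda-V)\sigma=2\tau\Theta,\quad
(S\Theta)'=S(ztJ'-\Lambda R\sigma),\quad
(S\Theta)''+\Lambda S\Theta=2\Lambda TS\sigma .
\]
So $a=\sqrt S\sigma$ and $b=\sqrt S\,\Theta/z$ satisfy
\[
a''+2\rho a'+P_1a=2z\tau b,\qquad b''-2\rho b'+P_2b=2zTa,
\]
where, with $L=\Lambda+\epsilon^2$,
\begin{align*}
P_1&=\Lambda-V+\rho^2+\rho'=L+2(k+1)(2k-1)y-(2k+1)(4k-1)y^2,\\
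P_2&=\Lambda+\rho^2-\rho'=L-2(k+1)y+(2k+1)y^2 .
\end{align*}
Even solutions correspond exactly to the data $a'(0)=b'(0)=0$, and odd ones to $a(0)=b(0)=0$.

We regard $P_1,P_2$ as polynomials on $0\le y\le1$. Let $D_1=(P_1-P_2)/(2\tau)$ for $y\le y_d$, and continue it as follows.
\begin{itemize}
\item For $k\ge4$, $y_d<1/4$ is the maximum point of this quotient, and $D_1$ is constant for $y\ge y_d$.
\item For $k=2,3$, $y_d=(k+1)/(4k+2)$, and $\tau D_1$ is constant for $y\ge y_d$.
\end{itemize}
With $D_2=2k(2k+1)(y-y_d)_+^2/T$, we have in both cases
\[
P:=P_2+2\tau D_1=P_1+2TD_2 .
\]
The functions $y^{2/k}D_1$ and $D_2/y$ are nondecreasing, and $D_1D_2<\Lambda$ by the bounds given below. Put $U_1=2\Lambda T+D_1P_1$ and $U_2=2\Lambda\tau+D_2P_2$, and define
\[
\mathcal G=2za'b'-D_1a'^2-D_2b'^2,\qquad
\mathcal U=U_1a^2-2zPab+U_2b^2,\qquad \mathcal H=\mathcal G-\mathcal U .
\]
Direct differentiation gives
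\begin{align}
\mathcal G'={}&2U_1aa'+2U_2bb'-2zP(ab)'\notag\\
&+2\rho(ky\,\partial_yD_1+2D_1)a'^2+2\rho(ky\,\partial_yD_2-2D_2)b'^2,\label{G}
\end{align}
and the second line is nonnegative. At infinity $a=w_++w_-$ and $zb=\epsilon a'+\epsilon^2a+zj+o(1)$, which gives
\[
\mathcal H(\infty)=2z\omega(\mathcal E_--\mathcal E_+).
\]
So it suffices to find, for each parity, a solution with $\mathcal H(\infty)>0$.

One has $U_1U_2-\Lambda P^2=(\Lambda-D_1D_2)(4\Lambda\tau T-P_1P_2)$. Let $y_*$ be the first zero of $P_1P_2-4\Lambda\tau T$ in $[0,1-\omega]$, or $y_*=1-\omega$ if there is none. At a zero, $U_1/P=P_1/(2\tau)>0$. For $y\le1/2$,
\[
P_1P_2-4\Lambda\tau T\ge\Lambda\big(\Lambda-4-4(k-2)y-4(k^3+k^2-k+1)y^2\big)-\tfrac14k^2(k+1).
\]
Hence a zero satisfies $y_*\ge1/4$ if $k\ge3$. If $k=2$, it satisfies $y_*\ge0.2$, and $y_*\ge0.3$ when $\Lambda\ge9$.

\begin{lemma}\label{ineq}
\begin{itemize}
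\item[\rm(1)] For $0<y\le y_*$ one has $2(k-1)\partial_yU_1>(\partial_yP)^2$, except possibly when $k=2$, $\Lambda<9$ and $y<0.1$.
\item[\rm(2)] If $y_*<1-\omega$, then for $y\ge y_*$ and $i=1,2$,
\[
U_i(y)/U_i(y_*)\ge\chi(y):=\max_{[y_*,y]}P\big/P(y_*).
\]
\end{itemize}
\end{lemma}

We first finish the proof of Proposition~\ref{key}. For each parity there is a nonzero solution with $\mathcal H\ge0$ at $y=y_*$. If $y_*=1-\omega$, this holds because $\mathcal G$ is indefinite and $\mathcal U$ is not positive definite at $x=0$.

Otherwise let $\mathcal U_*\ge0$ be the form $\mathcal U$ with coefficients frozen at $y_*$. Its kernel contains a positive vector. Put $F=\mathcal G-\chi\,\mathcal U_*$. By \eqref{G} and Lemma~\ref{ineq}(2), $F'\ge0$ whenever $a,b,a',b'\ge0$, and $F>0$ forces $a'b'>0$. So the conditions $a,b\ge0$, $a',b'>0$, $F>0$ persist up to $y_*$. As in Lemma~\ref{cone}, suitable odd data satisfy them, and even data in $\ker\mathcal U_*$ are a limit of data which do.

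Since $yP_2$ increases, $\partial_yU_2\ge2\Lambda(k-1)$. So Lemma~\ref{ineq}(1) shows that $\partial_y\mathcal U>0$, and $\mathcal H$ increases strictly for $y<y_*$.

In the exceptional case we have $\omega<2/3$, so $0.6\le\rho\le\epsilon$ for $y\le0.1$. There we add $4\rho y\,\theta\,aa'$ to $\mathcal H$, with $\theta=7(1-10y)$. This term vanishes at $y=0.1$ and at infinity. The derivative of the sum, divided by $4\rho y$, is
\begin{multline*}
(\partial_yD_1+D_1/y+\theta)a'^2+\big(4gy\theta/\rho-7\rho(6-100y)\big)aa'\\
+(\partial_yU_1-\theta P_1)a^2-2z(11-7y+70y^2)ab+2\Lambda b^2 .
\end{multline*}
Here $\partial_yD_1\ge12-64y$. The coefficient of $a'^2$ is at least $31-166y$, and that of $aa'$ lies between $-7\epsilon(6-100y)_+$ and $28\epsilon$. So the first line is at least $-14.3\epsilon^2a^2$. Also $\partial_yU_1-\theta P_1\ge11\Lambda+5\epsilon^2$. The total is therefore at least $61a^2-22z|ab|+2\Lambda b^2$, which is positive definite.

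Thus $\mathcal H(\infty)>0$ in all cases, and Proposition~\ref{key} follows.

\subsection*{Proof of Lemma~\ref{ineq}}

Part (2) holds for $U_i$ whenever both $U_i$ and $U_i/P$ are nondecreasing.

\smallskip\noindent\emph{The case $k\ge4$.}
The constant $D=\max D_1$ satisfies $k^2/(k+1)\le D\le k^2/4$, and $D_2\le4.5$. For $y\le y_d$,
\[
\partial_yU_1\ge2\Lambda(k^2-1),\qquad 0\le\partial_yP\le2(k+1)(2k-1).
\]
For $y\ge y_d$ we have $-D\,\partial_yP_1\le D(12k^2+2k)\le\frac32\Lambda(k^2-1)$, and so
\[
\partial_yU_1\ge\tfrac12\Lambda(k^2-1),\qquad 0\le\partial_yP\le2(k-1)D+2k\le\tfrac23k^2(k-1).
\]
Both sets of bounds give (1).

For (2), the quotient $U_2/P=(2\Lambda+D_2P_2/\tau)/(2D+P_2/\tau)$ increases, because $D_2$ increases, $P_2/\tau$ decreases and $DD_2<\Lambda$. Since $U_1$ is concave and $P$ is convex and increasing, the claim for $U_1$ only needs checking at $y=1$. By divided differences between $y_*$ and $1$, it follows from the inequality
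\[
D\big(4k^2+1+(8k^2+2k-1)y\big)+P_1\frac{(k-1)D+ky}{\tau}\le2\Lambda(k^2-1)
\]
at $y=y_*$. The first term is at most $(\frac12+y)\Lambda(k^2-1)$. As $P_1\le\Lambda(1+\frac5{4k})$ and $\tau\ge ky$, it remains to see that
\[
\Big(1+\frac5{4k}\Big)\Big(\frac{k(k-1)}{4y}+1\Big)\le\Big(\frac32-y\Big)(k^2-1).
\]
This holds at $y=1/4$ and at $y=1$, hence between them by convexity.

\smallskip\noindent\emph{The case $k=3$.}
Here $\Lambda\ge16$, $D_1\le2.3$ and $D_2\le2.4$. For $y\le2/7$ we have $\partial_yD_1=45/\tau^2-21$. For $y\ge2/7$ we have $\partial_yU_1=16\Lambda-132+\frac{24}7(78.5-2L)/\tau^2$. These formulas give
\[
\begin{array}{c|ccc}
y&[0,0.1]&[0.1,2/7]&[2/7,1]\\\hline
\partial_yU_1\ge&416&184&124\\
|\partial_yP|\le&40&24.6&6
\end{array}
\]
and (1) follows. For $y\ge1/4$ we have $\partial_yP\le6$, $U_1/P\le2T+D_1\le20.3$, $U_2/P\le2\tau+D_2\le8.4$, and $\partial_yU_2\ge64$. So both $U_i$ and $U_i/P$ increase, which gives (2).

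\smallskip\noindent\emph{The case $k=2$.}
Here $\Lambda\ge6.4$, $D_1\le1.41$ and $D_2\le2.45$. For $y\le0.3$ we have $\partial_yD_1=32/\tau^2-20$, and for $y\ge0.3$
\begin{equation}\label{U1}
\partial_yU_1=6\Lambda-63+1.8(53-L)/\tau^2 .
\end{equation}
If $\Lambda\ge9$ and $0<y\le0.1$, then $2\partial_yU_1\ge18(18-64y)>(18-70y)^2$. If $\Lambda\le9$, then $y_*\le1/2$, since $P_1P_2<(\Lambda+1)^2<4\Lambda\tau T$ at $y=1/2$. We therefore get
\[
\begin{array}{c|cccc}
y&[0.1,0.15]&[0.15,0.25]&[0.25,0.3]&[0.3,y_*]\\\hline
\partial_yU_1\ge&64&38&23&10\\
|\partial_yP|\le&11&7.5&3&4
\end{array}
\]
and (1) follows.

For $y\ge0.2$ we have $\partial_yP\le4\le P/\tau$, and $U_2/\tau$ is nondecreasing. This gives (2) for $U_2$. On $[0.2,0.3]$ we have $U_1/P\le5.3$, so $U_1$ and $U_1/P$ increase there. If $\Lambda\ge12$, they also increase on $[0.3,1]$, because \eqref{U1} gives
\[
\partial_yU_1\ge4(8.9\Lambda-14.4)/(\Lambda+1.8)\ge4U_1/P .
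\]
If $\Lambda\le12$, then $U_1$ is concave and $\chi$ is convex for $y\ge\max(0.3,y_*)$, and $\max P=P(1)$. So we only need $U_1(1)/P(1)\ge P_1(y_*)/(2\tau(y_*))$. This follows from
\[
\frac{8.9\Lambda-14.4}{\Lambda+3.6}\ge\frac{\Lambda+3.32}{2(1+y_*)} .
\]
By concavity of the left side, it is enough to check $\Lambda=6.4$ and $9$ with $y_*=0.2$, and $\Lambda=9$ and $12$ with $y_*=0.3$. All four hold. \qed

\section{Spectral stability at all frequencies}\label{s6}

\subsection*{The Evans function}

Let $\Im\Lambda\ge0$, with $z$ in the closed first quadrant. Choose $\Im\nu_\pm>0$ in the interior and extend $\nu_\pm$ by continuity. In the variables $h_\pm=w_\pm/(2\omega\pm z)$, $h_1=h_++h_-$, $h_2=(h_+-h_-)/z$, system \eqref{w} becomes
\begin{equation}\label{h}
\begin{aligned}
\ddot h_1&=(V_0-\Pi-4\Gamma)h_1-2\Lambda(\omega B+\Gamma/\omega)h_2,\\
\ddot h_2&=(V_0-\Pi)h_2-2\omega Bh_1 ,
\end{aligned}
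\end{equation}
which makes sense for all $\Lambda$. The vector $\chi=\sqrt t\,(h_+,h_-)$ satisfies
\[
\chi''+N^2\chi=\mathcal V\chi,\qquad N=\operatorname{diag}(\nu_+,\nu_-),\qquad
|\mathcal V|+|\mathcal V'|\le C(1+|z|)y,
\]
uniformly for $\omega$ away from $0$. For large $x$, the contraction principle gives a unique exponentially small solution of
\[
Z(x)=\int_x^\infty e^{iN(x'-x)}(Z^2-\mathcal V)(x')\,e^{iN(x'-x)}dx' .
\]
We call a solution \emph{outgoing} if $\chi'=(iN+Z)\chi$ for large $x$. When $\Im\nu_\pm>0$, these are exactly the decaying solutions. They form a plane which is continuous in $(\Lambda,\omega)$ and analytic in $\Lambda\notin[(1-\omega)^2,\infty)$.

Put $\sG=\left[\begin{smallmatrix}\omega&\Lambda/2\\ \Lambda/2&\omega\Lambda\end{smallmatrix}\right]$, so that $h^T\sG h=\sum_\pm(2\omega\pm z)h_\pm^2$ for $h=(h_1,h_2)$. Given a local basis of outgoing solutions, let $\sA,\sB$ be the $2\times2$ matrices whose columns are
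\[
h(0),\ \sG\dot h(0)\quad\text{(odd case)},\qquad\qquad
\dot h(0),\ -\sG h(0)\quad\text{(even case)}.
\]
At $\Lambda=0$ the outgoing plane is spanned by $(0,\sqrt S)$ and a solution with $h_1=\rho\sqrt S$. In the even case the columns belonging to $(0,\sqrt S)$ vanish at $\Lambda=0$, and near this point we divide them by $\Lambda$. Set $\sM=\sB\sA^{-1}$, which does not depend on the basis. For $\Lambda\notin[0,\infty)$, the numbers $\pm iz$ are eigenvalues of $A_\omega$ of the given parity if and only if $\det\sA=0$.

\begin{lemma}\label{AB}
\begin{itemize}
\item[\rm(1)] The matrices $\sA$ and $\sB$ have no common null vector.
\item[\rm(2)] $\Im(\sA^*\sB)\ge0$ for real $\Lambda<(1+\omega)^2$.
\item[\rm(3)] At $\Lambda=0$, $\dim\ker\sA=1$ in the odd case. In the even case $\dim\ker\sA=1$ if $Q'=0$; otherwise $\sA$ is invertible and $\sM_{22}=-2\omega S(0)/Q'$.
\end{itemize}
\end{lemma}

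\begin{proof}
For real $\Lambda$ the flux $\Im(h^*\sG\dot h)$ is conserved. If $\Lambda<(1+\omega)^2$, only $h_+$ can contribute to it at infinity, and its contribution is nonnegative. This is (2).

Part (1) is clear when $\sG$ is invertible, that is, for $\Lambda\ne0,4\omega^2$. At $z=2\omega$ the equation for $h_+$ is closed, so a common null vector has $h_+\equiv0$. Then $\ddot h_-=V_0h_-$ with $V_0>0$, and this equation has no nonzero decaying even or odd solution. At $\Lambda=0$ in the odd case, (1) and (3) follow from the explicit basis.

In the even case we use $\sL_+\partial_\omega\phi=\phi$ to choose a decaying solution of \eqref{ev} with $I=\phi+O(\Lambda)$ and $X=\Lambda\partial_\omega\phi+O(\Lambda^2)$. If $I=((\sigma+\delta)\phi_1,(\sigma-\delta)\phi_2)$, then $\phi^T\sL_-I=-(S\delta)'$. Hence $S(0)\delta(0)=\Lambda Q'/4+O(\Lambda^2)$. After division by $\Lambda$, this solution gives at $\Lambda=0$ the column $\big(0,\,Q'/(4\omega\sqrt{S(0)})\big)$ of $\sA$, and the second entry of its column in $\sB$ is $-\sqrt{S(0)}/2$. The other column has nonzero first entry in $\sA$ and zero second entry in $\sB$. This proves (1) and (3).
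\end{proof}

\begin{lemma}\label{far}
We have $\det\sA\ne0$ in each of the following cases:
\begin{itemize}
\item[\rm(1)] $\Lambda\ge(1+\omega)^2$;
\item[\rm(2)] $|\Lambda|$ is large, locally uniformly in $\omega$;
\item[\rm(3)] $\epsilon$ is small and $|z|\ge C_0\epsilon^2$, with $C_0$ depending only on $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) is Corollary~\ref{noout}. For the others, write $\chi=\chi_o+\chi_i$ and $\chi'=iN(\chi_o-\chi_i)$. Outgoing solutions satisfy $\chi_i=K\chi_o$, where
\[
K(x)=\int_x^\infty e^{iN(x'-x)}(1+K)\mathcal W(1+K)\,e^{iN(x'-x)}dx',\qquad \mathcal W=(2iN)^{-1}\mathcal V .
\]
If $\|K\|<1$ on $[0,\infty)$, then $\det\sA\ne0$. For large $|z|$, the norm $\|\mathcal W\|_{L^1}$ is bounded, and integration by parts shows that the term without $K$ is $O(1/|z|)$. Gronwall's inequality gives (2).

For small $\epsilon$ we have $\|\mathcal W\|_{L^1}\le C(1+|z|)\epsilon/\min|\nu_\pm|$. This is small unless $|z|\le C_0\epsilon^2$ or $|z-2|\le C_0\epsilon^2$. In the latter region $|\nu_+|\ge1$, $\nu_-=O(\epsilon)$, and
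\[
\mathcal V_{++},\mathcal V_{-+}=O(y),\qquad \mathcal V_{+-}=O(\epsilon^2y),\qquad
\mathcal V_{--}=2(k-1)y+O(\epsilon^2y).
\]
After the rescaling $x\mapsto x/\epsilon$, the potential $2(k-1)y$ tends to $(k-1)\cosh^{-2}kx>0$, which has no eigenvalue and no zero-energy resonance. So the outgoing Green's function of $-\partial_x^2+2(k-1)y-\nu_-^2$ is $O(\epsilon^{-1}+|x'|)$. An even or odd outgoing solution, extended to $\R$, therefore satisfies in the supremum norm
\[
\|\chi_+\|\le C\epsilon\|\chi_+\|+C\epsilon^3\|\chi_-\|,\qquad
\|\chi_-\|\le C\|\chi_+\|+C\epsilon^2\|\chi_-\| .
\]
It vanishes if $\epsilon$ is small.
\end{proof}

Call $\omega$ \emph{good} if, for both parities, $\det\sA\ne0$ for $\Im\Lambda>0$, and $\Im\sM$ is bounded below in an upper half-neighbourhood of each real point.

\begin{lemma}\label{clopen}
The set of good frequencies is open and closed in $(0,1)$.
\end{lemma}

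\begin{proof}
Let $\omega_0$ lie in its closure. By Hurwitz's theorem, $\det\sA\ne0$ for $\Im\Lambda>0$ at $\omega_0$. By Lemma~\ref{far}, the real zeros form a compact subset of $(-\infty,(1+\omega_0)^2)$, and by analyticity this set contains no interval. Cover it by the diameters of finitely many small upper half-discs $\Omega$, with $\det\sA\ne0$ on their closed arcs. For $\omega$ near $\omega_0$ there are no zeros outside the sets $\overline\Omega$, and $\|\sM\|<C_1$ on the arcs.

For $C\ge C_1$, the function $\det(\sB+iC\sA)$ has no zeros on $\partial\Omega$; on the diameter this follows from Lemma~\ref{AB}(1),(2). So its number of zeros in $\Omega$ does not depend on $C\ge C_1$ or on $\omega$ near $\omega_0$. Taking a good $\omega$ and a large $C$, we see that this number is zero.

Thus $\Phi=\sA(\sB+iC\sA)^{-1}$ is analytic in $\Omega$ and continuous on $\overline\Omega$. We have $\Im\Phi\le0$ on the diameter and $\Im\Phi<0$ on the arc, hence $\Im\Phi<0$ in $\Omega$. So $\sA$ is invertible and $\Im\sM>-C$ there. All $\omega$ near $\omega_0$ are therefore good.
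\end{proof}

\subsection*{The nonrelativistic limit}

Rescale $(x,\Lambda,h_2)\mapsto(x/\epsilon,\epsilon^4\Lambda,h_2/\epsilon^2)$. System \eqref{h} and its outgoing plane then extend continuously to $\epsilon=0$. There $\sG=\operatorname{diag}(1,\Lambda)$, and the system is the linearized nonlinear Schr\"odinger equation
\begin{gather*}
\ell_+h_1=2\Lambda h_2,\qquad \ell_-h_2=2h_1,\\
\ell_-=-\partial_x^2+1-\frac{k+1}{\cosh^2kx},\qquad
\ell_+=-\partial_x^2+1-\frac{(k+1)(2k+1)}{\cosh^2kx}.
\end{gather*}
This problem has no eigenvalue $\Lambda<0$ if $k=2$, and exactly one, which is simple, if $k>2$ \cite{VK,GSS,CGNT}. Lemma~\ref{AB} holds for it by the same proof, with $Q'$ replaced by the slope of the Schr\"odinger charge, which vanishes only for $k=2$.

The limit problem is good. Let $\varphi=\cosh^{-1/k}kx$ and $\mathfrak q=\int_0^\infty\varphi^2|(h_2/\varphi)'|^2dx$. For a decaying solution with boundary vectors $\mathsf a,\mathsf b$, integration by parts gives
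\[
\Im(\mathsf a^*\mathsf b)=\Im\Lambda\cdot
\begin{cases}
\mathfrak q&\text{in the even case},\\
\mathfrak q+2\Re\big(\bar h_2(0)h_2'(0)\big)&\text{in the odd case}.
\end{cases}
\]
For $\Im\Lambda>0$ we have $\mathfrak q>0$, so $\det\sA\ne0$. In the even case $\Im\sM\ge0$. In the odd case, the form $\int_0^1\varphi^2|(h_2/\varphi)'|^2dx+|h(0)|^2$ is positive definite on the four-dimensional space of all solutions. So it controls $|h_2'(0)|^2$, locally uniformly in $\Lambda$, and $\Im\sM$ is locally bounded below.

The proof of Lemma~\ref{clopen}, applied in the rescaled variables and combined with Lemma~\ref{far}(3), now shows that all $\omega$ close to $1$ are good. By Lemma~\ref{clopen}, \emph{every $\omega\in(0,1)$ is good}. Since \eqref{ev} has real coefficients, $\sigma(A_\omega)\subset\R\cup i\R$.

\subsection*{Real eigenvalues}

Near a zero $\Lambda_0<(1-\omega)^2$ of $\det\sA$, the matrix $\sM$ is meromorphic. The lower bound on $\Im\sM$ forces
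\begin{equation}\label{pole}
\sM=\frac{\mathsf R}{\Lambda_0-\Lambda}+O(1),\qquad \mathsf R\ge0 .
\end{equation}
By Lemma~\ref{AB}(1), $\sA^{-1}$ then has a simple pole, so the order of the zero equals $\dim\ker\sA$. Let $\mathcal N(\omega)$ be the number of negative zeros for both parities, counted with order. It is the total geometric multiplicity of the positive eigenvalues of $A_\omega$, and it can change only when a zero passes through $\Lambda=0$.

In the odd case $\Lambda=0$ is always a simple zero, so nothing passes through it. In the even case a passage is possible only at $\omega=\omega_k$ for $k\ge3$, or at $\epsilon=0$ (in the rescaled variables) for $k=2$. For nearby parameters there is exactly one small zero $\Lambda_0$, and it is real. The remainder in \eqref{pole} is uniformly bounded, while by Lemma~\ref{AB}(3) the entry $\sM_{22}(0)$ tends to infinity with the sign of $-Q'$. Hence $\Lambda_0$ has the sign of $-Q'$.

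We now start from the values of $\mathcal N$ at $\epsilon=0$ and use Lemma~\ref{charge}. For $k=2$ we get $\mathcal N\equiv0$. For $k\ge3$ we get $\mathcal N=1$ on $(\omega_k,1)$ and $\mathcal N=0$ on $(0,\omega_k]$. This proves Theorem~\ref{main}. \qed

\end{document}
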